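\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,array}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\nt}[1]{\mathit{#1}}
\newcommand{\tD}{\mathsf{D}}
\newcommand{\tS}{\mathsf{S}}
\newcommand{\tK}{\mathsf{K}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\ee}{\mathtt{e}}
\newcommand{\inc}{\mathtt{inc}}
\newcommand{\dec}{\mathtt{dec}}
\newcommand{\zero}{\mathtt{zero}}
\newcommand{\full}{\mathtt{full}}
\newcommand{\bul}{{\bullet}}
\newcommand{\EXP}{\mathrm{EXPTIME}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\step}[1]{\xrightarrow{#1}_n}

\title{Context-Sensitive Languages, Higher-Order Grammars and Safety}
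\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{language theory, infinite graphs, higher-order grammars,
  collapsible pushdown automata, well-quasi-orders}

\begin{document}

\begin{abstract}
  We compare two families of infinite automata: the rational graphs,
  which accept the context-sensitive languages, and the graphs of
  higher-order grammars, which accept the same languages as
  collapsible pushdown automata. In 2008, Inaba and Maneth proved that
  \emph{safe} higher-order grammars only generate context-sensitive
  languages. Kobayashi, Inaba and Tsukada removed the safety
  assumption up to order~3 and left the general case open.

  We settle it in the negative. There is a grammar of order~6 whose
  language is not context-sensitive, and there is one of order~7 over
  a single letter. In fact, for every $k\geq 6$ some language of order
  $k$ is hard for $(k-5)$-fold exponential time, so that every
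  elementary language reduces to the language of a fixed grammar. The
  same construction refutes the higher-order version of Kruskal's tree
  theorem conjectured by Asada and Kobayashi.
\end{abstract}

\maketitle

\section{Introduction}

The levels of Chomsky's hierarchy can be described by grammars, by
machines, and also by families of infinite automata, that is, of
countable labelled graphs with initial and final vertices. At the
context-sensitive level this role is played by the rational graphs
\cite{MS01}, and already by their synchronized and synchronous
sub-families \cite{Ris02}. Carayol and Meyer \cite{CM06} derived these
results from tiling systems and studied how they depend on the degree
of the graphs and on their initial vertices. They ended by asking
whether some tractable family of graphs accepts the context-sensitive
languages.

The best known tractable families extend the context-free level.
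Higher-order pushdown automata \cite{Mas74} accept the languages of
the higher-order grammars which satisfy a syntactic restriction called
\emph{safety} \cite{Dam82,DG86,KNU02}. Their transition graphs, after
closure under $\eps$-edges, form Caucal's hierarchy \cite{Cau02,CW03}.
Grammars without this restriction correspond to collapsible pushdown
automata \cite{HMOS08}, and their graphs still unfold into trees with
a decidable monadic second-order theory \cite{Ong06}.

This work concerns the position of these families with respect to the
context-sensitive level. At order~2, safety makes no difference
\cite{AMO05}: one obtains the indexed languages, which are
context-sensitive \cite{Aho68}. Inaba and Maneth \cite{IM08} proved
that the safe languages of all orders are context-sensitive and belong
to NP. Kobayashi, Inaba and Tsukada \cite{KIT14} proved
context-sensitivity for arbitrary grammars of order~3, and left open
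whether it holds at all orders. In terms of infinite automata, the
question is whether the graph of every grammar is trace-equivalent to
a rational graph. To our knowledge, the strongest lower bound known
for the language of a fixed grammar was the NP-hardness of some
indexed languages \cite{Rou73}.

Our main contribution is a negative answer: \emph{there is a language
  of order~6 which is not context-sensitive}
(Theorem~\ref{thm:main}). One more order gives such a language over a
single letter (Theorem~\ref{thm:unary}). Moreover, no elementary bound
on time or space holds for all orders. Under logarithmic-space
reductions, the safe languages generate NP, whereas the unrestricted
ones generate all elementary languages (Theorem~\ref{thm:elem}).

Table~\ref{tab:results} places these results among the earlier ones.
The symbol $\subset$ means that all languages of the given family
(row) and order (column) are context-sensitive, and $\not\subset$ that
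some are not. Orders 4 and 5, and the cell with a question mark, are
not treated here.

\begin{table}[ht]
  \centering
  \renewcommand{\arraystretch}{1.4}
  \begin{tabular}{l||c|c|c|c}
    \textbf{Grammars} & Order $2$ & Order $3$ & Order $6$
    & Order $\geq 7$\\ \hline\hline
    Safe & $\subset$ \cite{Aho68} & $\subset$ \cite{IM08}
    & $\subset$ \cite{IM08} & $\subset$ \cite{IM08}\\ \hline
    Arbitrary, one letter & $\subset$ \cite{AMO05}
    & $\subset$ \cite{KIT14} & ?
    & $\not\subset$ (Thm.~\ref{thm:unary})\\ \hline
    Arbitrary & $\subset$ \cite{AMO05} & $\subset$ \cite{KIT14}
    & $\not\subset$ (Thm.~\ref{thm:main})
    & $\not\subset$ (Thm.~\ref{thm:main})\\ \hline
  \end{tabular}
  \medskip
  \caption{Higher-order languages and context-sensitivity.}
  \label{tab:results}
\end{table}

The positive results rest on shortening the parts of a derivation
which produce no letter. We show that such parts can carry out a very
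long computation, whose correctness is certified by a short word. The
grammar creates $n$ distinct tokens and represents counters by
colouring them. To update a counter, it builds a new collection by
drawing exactly $n$ times from the old one. It cannot compare tokens,
so it may draw the same token twice and thereby miscount. But it then
loses some other token for ever. A derivation which ends by writing
out all $n$ tokens has therefore made no error.

Two ingredients of this argument are borrowed. Making a lossy machine
reliable by checking that a fixed budget has been preserved is a
standard technique for lossy counter machines \cite{May03,Sch10}.
Committing to a non-deterministic choice by passing its outcome to a
continuation is also classical; see \cite{KS15} for its use in
higher-order grammars. Once counters are available, our lower bounds
come from Engelfriet's theorem on multi-head higher-order pushdown
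automata \cite{Eng91}.

Finally, we consider a conjecture of Asada and Kobayashi \cite{AK17},
which extends Kruskal's tree theorem to simply typed $\lambda$-terms
and on which their pumping lemma for higher-order languages is
conditional. They proved it up to order~3 \cite{AK18}. We show that it
fails at order~5, already for Church numerals
(Theorem~\ref{thm:kruskal}).

\smallskip
\textbf{Outline.} Section~\ref{sect:defs} recalls higher-order
grammars and the known results we use. Section~\ref{sect:counters}
contains the simulation of bounded counters. Its consequences for
languages and infinite automata are drawn in
Section~\ref{sect:languages}, and Section~\ref{sect:embedding} deals
with well-quasi-orders.

\section{Definitions}
\label{sect:defs}

\subsection{Notations}

We write $\Sigma$ for a finite alphabet, $\eps$ for the empty word,
$|x|$ for the length of a word $x$ and $x_i$ for its $i$-th letter.
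The set of integers between $i$ and $j$ is $[i,j]$. The edges of our
graphs are labelled by letters or by $\eps$. The language of a graph
with initial and final vertices consists of the labels of the paths
leading from the former to the latter. Two such graphs are
\emph{trace-equivalent} if their languages are equal.

\emph{Types} are built from a ground type $o$ by the operation
$\sigma\to\tau$, which associates to the right. Their \emph{order} is
given by
\[
  \ord(o)=0,\qquad
  \ord(\sigma\to\tau)=\max(\ord(\sigma)+1,\ \ord(\tau)).
\]
\emph{Terms} are built from typed symbols and variables by
application, which associates to the left. A term is \emph{ground} if
it has type $o$, and \emph{closed} if it contains no variable. Each
letter is regarded as a symbol of type $o\to o$, and a symbol $\ee$ of
type $o$ marks the end of a word.

\subsection{Higher-order grammars}

\begin{defi}
  A \emph{grammar} over $\Sigma$ consists of finitely many typed
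  non-terminals, among which an axiom of type $o$, and finitely many
  rules
  \[
    F\,x_1\cdots x_m\to t .
  \]
  Here $F$ is a non-terminal, its \emph{parameters} $x_i$ are distinct
  variables, both sides are ground, and $t$ is built from letters,
  $\ee$, non-terminals and the $x_i$. A non-terminal may have several
  rules, or none. The \emph{order} of the grammar is the largest order
  of the type of a non-terminal.
\end{defi}

Thus a grammar has order at most $k$ when all arguments of its
non-terminals have order less than $k$.

The \emph{graph} of a grammar has the closed ground terms as vertices.
It has an edge labelled by $a$ from $a\,t$ to $t$ for each letter $a$.
For each rule as above, it has an $\eps$-edge from $F\,t_1\cdots t_m$
to $t[t_1/x_1,\ldots,t_m/x_m]$. We write $L(t)$ for the set of labels
of the paths from $t$ to $\ee$. The language of the grammar is $L(Z)$,
where $Z$ is the axiom. This is the usual outside-in semantics. A
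language \emph{has order $k$} if it is the language of a grammar of
order at most $k$. Orders 0, 1 and 2 give the regular, context-free
and indexed languages.

In a right-hand side we allow the abbreviation $\lambda y.\,t$, with
$t$ ground. It stands for $H\,z_1\cdots z_r$, where the $z_i$ are the
variables of $t$ other than $y$, and $H$ is a new non-terminal whose
only rule is $H\,z_1\cdots z_r\,y\to t$.

\begin{exa}
  The rules $Z\to F\,a$, \ $F\,f\to f\,\ee$ \ and \
  $F\,f\to F\,(\lambda y.\,f\,(f\,y))$ form a grammar of order~2, whose
  language is $\{a^{2^n}\mid n\geq 0\}$.
\end{exa}

The following notation summarizes finitely many rewriting steps. Let
$\rhd$ be the least relation between vertices and sets of vertices
such that:
\begin{itemize}
\item $t\rhd\{t\}$;
\item if $t$ begins with a non-terminal, its successors are
  $t_1,\ldots,t_m$ (where $m\geq 0$), and $t_i\rhd U_i$ for all $i$,
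  then $t\rhd U_1\cup\cdots\cup U_m$.
\end{itemize}
If $t\rhd U$, then each vertex of $U$ is reachable from $t$ by
$\eps$-edges, and each path from $t$ to $\ee$ begins with a path of
$\eps$-edges to a vertex of $U$. In particular
$L(t)=\bigcup_{u\in U}L(u)$. If moreover $u\rhd U_u$ for all $u\in U$,
then $t\rhd\bigcup_{u\in U}U_u$.

\subsection{Context-sensitive languages and complexity classes}

Let $\exp_0(n)=n$ and $\exp_{k+1}(n)=2^{\exp_k(n)}$. The class
$k$-$\EXP$ consists of the languages decidable in deterministic time
$\exp_k(n^{O(1)})$. A language is \emph{elementary} if it belongs to
one of these classes.

The \emph{context-sensitive} languages are those accepted in
non-deterministic linear space. Each of them is decidable in
deterministic time $2^{O(n)}$. They are also the languages of rational
graphs between rational sets of vertices \cite{MS01,CM06}, a graph
being \emph{rational} if its vertices are words and its edges with
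each given letter are recognized by a finite transducer.

A pushdown of order 1 is a stack of symbols, and a pushdown of order
$j+1$ is a stack of pushdowns of order $j$. We will not need the
details of their operations. A \emph{multi-head} automaton has a fixed
number of two-way read-only heads, which move over the input between
two end markers. Besides the deterministic time hierarchy theorem, our
lower bounds use the following two results.

\begin{thm}[\cite{DG86}]
  \label{thm:dg}
  The language of a non-deterministic one-way automaton with a
  pushdown of order $j$ has order $j$.
\end{thm}

\begin{thm}[\cite{Eng91}]
  \label{thm:eng}
  For $j\geq1$, the non-deterministic multi-head automata with a
  pushdown of order $j$ accept exactly the languages in
  $(j-1)$-$\EXP$.
\end{thm}

For upper bounds, note that the unfolding of the graph of a grammar is
the tree generated by a recursion scheme: it suffices to join the
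right-hand sides of each non-terminal under a new terminal symbol.
Membership of a word $x$ is a property of this tree, checked by a tree
automaton of size $O(|x|)$. Ong's theorem therefore gives the
following.

\begin{thm}[\cite{Ong06}]
  \label{thm:ong}
  The unfolding of the graph of a grammar from its axiom has a
  decidable monadic second-order theory. For $k\geq1$, every language
  of order $k$ is in $k$-$\EXP$.
\end{thm}

\section{Grammars with bounded counters}
\label{sect:counters}

In this section we show that four additional orders provide a grammar
with counters, whose bound is read off the generated word. We proceed
in three steps. Lemma~\ref{lem:do} implements unreliable counter
instructions. Lemma~\ref{lem:complete} shows that every error leaves a
permanent mark. Proposition~\ref{prop:simulation} lets an arbitrary
grammar issue the instructions.

Fix a number $d\geq1$ of counters, and let
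\[
  I_d=\{\inc_r,\ \dec_r,\ \zero_r,\ \full_r\mid r\in[1,d]\}
\]
be the alphabet of \emph{instructions}, which we take disjoint from
$\Sigma$. For each bound $n\geq1$, an instruction acts as a partial
function on $[0,n]^d$. The instructions $\inc_r$ and $\dec_r$ add $1$
and $-1$ to the $r$-th counter, provided that the result lies in
$[0,n]$. The instructions $\zero_r$ and $\full_r$ change nothing, and
apply only if the $r$-th counter equals $0$ and $n$ respectively.

\begin{defi}
  A word over $\Sigma\cup I_d$ is \emph{$n$-executable} if its
  instructions can be applied from left to right, starting from
  $(0,\ldots,0)$, with bound $n$. For a language $C$ over
  $\Sigma\cup I_d$, we write $C[n]$ for the language over $\Sigma$
  obtained by erasing the instructions from the $n$-executable words
  of $C$.
\end{defi}

\subsection{From counters to stores}
\label{ssec:stores}

Let $\tD$ be any type. Closed terms of type $\tD$ are called
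\emph{tokens}, and the vectors in $\Gamma=\{0,1\}^d$ are called
\emph{colours}. We use the types
\[
  \tS=\underbrace{(\tD\to o)\to\cdots\to(\tD\to o)}_{\text{one for
      each colour}}\to o,\qquad
  \tK=\tS\to o,\qquad
  \tB=\tS\to\tK\to\tK ,
\]
whose orders exceed that of $\tD$ by 2, 3 and 4 respectively. In the
rules below, $v$ has type $\tD$, $s$ and $t$ have type $\tS$, $k$ has
type $\tK$, and $b$ and $b'$ have type $\tB$. We write
$\vec h=(h_c)_{c\in\Gamma}$ for a tuple of arguments of type
$\tD\to o$.

The non-terminals $\nt{Nil}$, of type $\tS$, and $\nt{Fail}$, of type
$\tD\to o$, have no rule. For each colour $c$, the non-terminal
$\nt{Add}_c$, of type $\tD\to\tS\to\tS$, has the two rules
\[
  \nt{Add}_c\,v\,s\,\vec h\to h_c\,v,
  \qquad\qquad
  \nt{Add}_c\,v\,s\,\vec h\to s\,\vec h .
\]
A \emph{store} is a closed term
$\nt{Add}_{c_1}v_1\,(\cdots(\nt{Add}_{c_m}v_m\,\nt{Nil})\cdots)$. We
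identify it with the list $(c_1,v_1)\cdots(c_m,v_m)$ of its
\emph{entries}. Its \emph{value} is the vector $c_1+\cdots+c_m$. By
induction on $m$, every store $s$ satisfies
\begin{equation}
  \label{eq:draw}
  s\,\vec h\ \rhd\ \{\,h_c\,v\mid (c,v)\text{ is an entry of }s\,\}
\end{equation}
for all closed arguments $\vec h$.

For each relation $R\subseteq\Gamma\times\Gamma$ we introduce a
non-terminal $\nt{Move}_R$ of type $\tB$. It has one rule for each
pair $(c,c')\in R$, namely
\[
  \nt{Move}_R\,s\,k\,t\ \to\
  s\ \nt{Fail}\cdots\nt{Fail}\
  \big(\lambda v.\,k\,(\nt{Add}_{c'}\,v\,t)\big)\
  \nt{Fail}\cdots\nt{Fail},
\]
where the abstraction is the argument of index $c$. It draws an entry
from $s$, changes its colour according to $R$, and adds it to $t$.
Indeed, by \eqref{eq:draw}, for stores $s,t$ and closed $k$,
\begin{equation}
  \label{eq:move}
  \nt{Move}_R\,s\,k\,t\ \rhd\
  \{\,k\,(\nt{Add}_{c'}\,v\,t)\mid (c,v)\text{ is an entry of }s,\
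  (c,c')\in R\,\}.
\end{equation}
Two more non-terminals serve to chain such moves and to start a chain:
\[
  \nt{Seq}\,b\,b'\,s\,k\,t\to b\,s\,(b'\,s\,k)\,t,
  \qquad\qquad
  \nt{Do}\,b\,k\,s\to b\,s\,k\,\nt{Nil}.
\]

With each instruction $\iota$ we associate two relations on colours,
where $\mathbf{u}_r$ is the $r$-th unit vector:
\[
  \renewcommand{\arraystretch}{1.25}
  \begin{array}{c|c|c}
    \iota & P_\iota & R_\iota\\ \hline
    \inc_r & \{(c,c+\mathbf{u}_r)\mid c(r)=0\}
    & \{(c,c)\mid c\in\Gamma\}\\
    \dec_r & \{(c,c-\mathbf{u}_r)\mid c(r)=1\}
    & \{(c,c)\mid c\in\Gamma\}\\
    \zero_r & \{(c,c)\mid c(r)=0\} & \{(c,c)\mid c(r)=0\}\\
    \full_r & \{(c,c)\mid c(r)=1\} & \{(c,c)\mid c(r)=1\}
  \end{array}
\]
We define closed terms $b_\iota^n$ of type $\tB$ by
\[
  b_\iota^1=\nt{Move}_{P_\iota},\qquad\qquad
  b_\iota^{n+1}=\nt{Seq}\ \nt{Move}_{R_\iota}\ b_\iota^n .
\]
For stores $s$ and $s'$, we write $s\step{\iota}s'$ if $s'$ has
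exactly $n$ entries $(c'_1,v_1)\cdots(c'_n,v_n)$ and there are entries
$(c_1,v_1),\ldots,(c_n,v_n)$ of $s$, not necessarily distinct, such
that $(c_1,c'_1)\in P_\iota$ and $(c_i,c'_i)\in R_\iota$ for all
$i\geq2$.

\begin{lem}
  \label{lem:do}
  For every instruction $\iota$, every $n\geq1$, every store $s$ and
  every closed term $k$ of type $\tK$,
  \[
    \nt{Do}\ b_\iota^n\,k\,s\ \rhd\ \{\,k\,s'\mid s\step{\iota}s'\,\}.
  \]
\end{lem}

\begin{proof}
  Writing $\cdot$ for the concatenation of lists, we show that
  \[
    b_\iota^n\,s\,k\,t\ \rhd\ \{\,k\,(s'\cdot t)\mid s\step{\iota}s'\,\}
  \]
  for every store $t$. For $n=1$ this is \eqref{eq:move}. The only
  successor of $b_\iota^{n+1}s\,k\,t$ is
  $\nt{Move}_{R_\iota}\,s\,(b_\iota^n\,s\,k)\,t$. By \eqref{eq:move},
  it is related by $\rhd$ to the set of all terms
  $b_\iota^n\,s\,k\,((c',v)\cdot t)$ such that $(c,v)$ is an entry of
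  $s$ and $(c,c')\in R_\iota$. The induction hypothesis, applied to
  each of them, gives the claim for $n+1$. The lemma follows by taking
  $t=\nt{Nil}$.
\end{proof}

\subsection{Complete stores are reliable}

The relation $\step{\iota}$ does not in general follow the instruction
$\iota$, since an entry can be drawn more than once.

\begin{exa}
  Let $d=1$ and $n=2$. From the store $(0,v_1)(0,v_2)$, the
  instruction $\inc_1$ can lead to $(1,v_1)(0,v_2)$, and then to
  $(1,v_2)(1,v_1)$, where it no longer applies. It can also lead to
  $(1,v_1)(0,v_1)$, where it can be repeated for ever. In the second
  case, the token $v_2$ has disappeared.
\end{exa}

The next lemma shows that every error causes such a loss.

\begin{lem}
  \label{lem:complete}
  Let $s_0$ be a store with $n$ entries, all of colour
  $\mathbf{0}=(0,\ldots,0)$, whose tokens $v_1,\ldots,v_n$ are
  distinct. A word $\iota_1\cdots\iota_m$ over $I_d$ is $n$-executable
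  if and only if there are stores
  \[
    s_0\step{\iota_1}s_1\step{\iota_2}\cdots\step{\iota_m}s_m
  \]
  such that each of $v_1,\ldots,v_n$ occurs in $s_m$.
\end{lem}

\begin{proof}
  Call a store \emph{complete} if it has $n$ entries and contains each
  of $v_1,\ldots,v_n$, necessarily once. The value of a complete store
  lies in $[0,n]^d$, and that of $s_0$ is $\mathbf{0}$.

  Suppose that the stores $s_i$ exist. Every token of $s_i$ occurs in
  $s_{i-1}$, so all these stores contain $v_1,\ldots,v_n$. They all
  have $n$ entries, so they are all complete. The $n$ entries drawn
  from $s_{i-1}$ to form $s_i$ thus carry distinct tokens. It follows
  that each entry of $s_{i-1}$ is drawn exactly once. If $\iota_i$ is
  $\inc_r$ or $\dec_r$, then one colour changes by $\mathbf{u}_r$ or
  $-\mathbf{u}_r$ respectively, and the others are preserved. If
  $\iota_i$ is $\zero_r$ or $\full_r$, then all colours are preserved,
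  and their $r$-th coordinates are all $0$ or all $1$ respectively. In
  each case $\iota_i$ applies to the value of $s_{i-1}$ and yields the
  value of $s_i$. Hence the word is $n$-executable.

  Conversely, let $s$ be complete and suppose that $\iota$ applies to
  its value. If $\iota=\inc_r$, the $r$-th counter is less than $n$,
  so some entry has a colour $c$ with $c(r)=0$. If $\iota=\dec_r$,
  some entry has a colour $c$ with $c(r)=1$. We apply $P_\iota$ to
  this entry and $R_\iota$ to each of the others. If $\iota$ is
  $\zero_r$ or $\full_r$, all colours in $s$ lie in the domain of
  $P_\iota=R_\iota$, and we keep every entry. In each case we get a
  complete store $s'$ with $s\step{\iota}s'$, whose value is the image
  under $\iota$ of that of $s$. We conclude by induction on $m$.
\end{proof}

\subsection{From grammars with counters to grammars}

Let $\bul$ and $\#$ be two new letters. For $n\geq1$ we define the
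\emph{padding}
\[
  \pi_n=w_1w_2\cdots w_n,\qquad\text{where }w_i=\bul^{i-1}\#.
\]
Its length is $n(n+1)/2$.

\begin{prop}
  \label{prop:simulation}
  Let $C$ be a language of order $j\geq2$ over $\Sigma\cup I_d$. There
  is a language $M$ of order $j+4$ over $\Sigma\cup\{\bul,\#\}$ such
  that, for all $x\in\Sigma^*$ and $n\geq1$,
  \[
    x\,\pi_n\in M\iff x\in C[n].
  \]
\end{prop}

\begin{proof}
  Let $G$ be a grammar of order at most $j$ for $C$, with axiom $Z$.
  We take $\tD=o\to o$, so that $\tS$, $\tK$ and $\tB$ have orders 3,
  4 and 5. The grammar for $M$ contains the rules of
  Section~\ref{ssec:stores} and three further groups of rules.

  \smallskip\noindent\emph{Output.} The first group consists of
  \begin{align*}
    \nt{Succ}\,v\,y&\to\bul\,(v\,y), &
    \nt{Put}_a\,k\,s&\to a\,(k\,s)\quad\text{for }a\in\Sigma,\\
    \nt{Stop}\,s&\to\ee, &
    \nt{Print}\,k\,s&\to s\,\big(\lambda v.\,v\,(k\,s)\big)\cdots
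    \big(\lambda v.\,v\,(k\,s)\big).
  \end{align*}
  Define tokens by $v_1=\#$ and $v_{i+1}=\nt{Succ}\,v_i$. Then
  $L(v_i\,t)=w_i\,L(t)$ for every closed ground term $t$. Let
  $p_0=\nt{Stop}$ and $p_{n+1}=\nt{Print}\,p_n$. By \eqref{eq:draw}
  and induction on $n$, every store $s$ whose tokens are among the
  $v_i$ satisfies
  \begin{equation}
    \label{eq:print}
    L(p_n\,s)=\{\,w_{i_1}\cdots w_{i_n}\mid
    v_{i_1},\ldots,v_{i_n}\text{ occur in }s\,\}.
  \end{equation}

  \smallskip\noindent\emph{Control.} The second group is a copy of $G$
  which passes a store along. For a type $\tau$, let $\tau^*$ be
  obtained by replacing each $o$ by $\tK$. An induction on $\tau$
  gives $\ord(\tau^*)=\ord(\tau)+4$. Let
  $\vec b=(b_\iota)_{\iota\in I_d}$ be new variables of type $\tB$,
  and $p$ a new variable of type $\tK$. For each non-terminal $F$ of
  $G$, of type $\tau$, we introduce a non-terminal $F^*$ such that
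  $F^*\,\vec b\,p$ has type $\tau^*$. A term $t$ of $G$ is translated
  into a term $t^*$ by starring the types of its variables and making
  the replacements
  \[
    F\mapsto F^*\,\vec b\,p,\qquad
    a\mapsto\nt{Put}_a,\qquad
    \iota\mapsto\nt{Do}\,b_\iota,\qquad
    \ee\mapsto p
  \]
  for $a\in\Sigma$ and $\iota\in I_d$. If $t$ has type $\tau$, then
  $t^*$ has type $\tau^*$. Each rule $F\,x_1\cdots x_m\to t$ of $G$
  gives the rule
  \[
    F^*\,\vec b\,p\,x_1\cdots x_m\,s\to t^*\,s .
  \]

  \smallskip\noindent\emph{Initialization.} The third group chooses
  the bound. The new axiom is $\nt{Start}$.
  \begin{align*}
    \nt{Start}&\to\nt{Init}\ (\nt{Move}_{P_\iota})_{\iota\in I_d}\
    (\nt{Print}\,\nt{Stop})\ \#\ (\nt{Add}_{\mathbf 0}\,\#\,\nt{Nil}),\\
    \nt{Init}\,\vec b\,p\,v\,s&\to\nt{Init}\
    (\nt{Seq}\,\nt{Move}_{R_\iota}\,b_\iota)_{\iota\in I_d}\
    (\nt{Print}\,p)\ (\nt{Succ}\,v)\
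    (\nt{Add}_{\mathbf 0}\,(\nt{Succ}\,v)\,s),\\
    \nt{Init}\,\vec b\,p\,v\,s&\to Z^*\,\vec b\,p\,s .
  \end{align*}
  The parameters inherited from $G$ have order at most $j+3$, and all
  others have order at most $5$. Since $j\geq2$, the grammar has order
  at most $j+4$.

  \smallskip\noindent\emph{Correctness.} For a closed term $t$ of $G$,
  let $t^{(n)}$ be obtained from $t^*$ by substituting $b_\iota^n$ for
  each $b_\iota$, and $p_n$ for $p$. Let $s^n$ be the store
  $(\mathbf 0,v_n)\cdots(\mathbf 0,v_1)$. After $n-1$ applications of
  the recursive rule of $\nt{Init}$, its arguments are
  $(b_\iota^n)_\iota$, $p_n$, $v_n$ and $s^n$. Hence
  \[
    M=\bigcup_{n\geq1}L\big(Z^{(n)}\,s^n\big).
  \]
  Let $t$ be a closed ground term of $G$, and $s$ a store. There are
  four cases.
  \begin{itemize}
  \item If $t$ begins with a non-terminal, the successors of
    $t^{(n)}s$ are the terms $t'^{(n)}s$ where $t'$ is a successor of
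    $t$. Indeed, the translation commutes with substitution.
  \item If $t=a\,t'$ with $a\in\Sigma$, the only edge from $t^{(n)}s$
    leads to $a\,(t'^{(n)}s)$.
  \item If $t=\iota\,t'$ with $\iota\in I_d$, then
    $t^{(n)}s\rhd\{t'^{(n)}s'\mid s\step{\iota}s'\}$ by
    Lemma~\ref{lem:do}.
  \item If $t=\ee$, then $t^{(n)}s=p_n\,s$.
  \end{itemize}
  In the first three cases, one edge of the graph of $G$ corresponds
  to a non-empty path in the new graph. By induction on the length of
  paths, in each direction, we obtain the following description. The
  words of $L(Z^{(n)}s^n)$ are the words $xy$ for which there are
  \begin{enumerate}
  \item a word of $C$ whose letters in $\Sigma$ spell $x$ and whose
    instructions are $\iota_1,\ldots,\iota_m$, and
  \item stores $s^n=s_0\step{\iota_1}\cdots\step{\iota_m}s_m$ with
    $y\in L(p_n\,s_m)$.
  \end{enumerate}
  By \eqref{eq:print}, such a word has exactly $n$ occurrences of
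  $\#$. Therefore $x\,\pi_n$ belongs to $M$ if and only if it belongs
  to $L(Z^{(n)}s^n)$, and its factor $y$ is then $\pi_n$. By
  \eqref{eq:print} again, $\pi_n\in L(p_n\,s_m)$ if and only if all of
  $v_1,\ldots,v_n$ occur in $s_m$. By Lemma~\ref{lem:complete}, stores
  as in (2) with this property exist if and only if the word in (1) is
  $n$-executable. Hence $x\,\pi_n\in M$ if and only if $x\in C[n]$.
\end{proof}

\begin{rem}
  In a safe grammar, an argument in a right-hand side may not contain
  a variable whose order is smaller than its own. The rules for
  $\nt{Move}_R$ violate this condition: the argument
  $\nt{Add}_{c'}\,v\,t$ has order 3 and contains the variable $v$ of
  order~1. This is where the outcome of a choice is recorded, so that
  it can be chosen again later.
\end{rem}

\section{The languages of higher-order grammars}
\label{sect:languages}

We now measure the power gained from the counters.
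Proposition~\ref{prop:heads} restates one direction of Engelfriet's
theorem in terms of the languages $C[n]$. Combined with
Proposition~\ref{prop:simulation}, it yields all our lower bounds.

\subsection{From multi-head automata to grammars with counters}

\begin{prop}
  \label{prop:heads}
  Let $j\geq2$, and let $L\subseteq\Sigma^*$ belong to
  $(j-1)$-$\EXP$. There are $d\geq1$ and a language $C$ of order $j$
  over $\Sigma\cup I_d$ such that $C[n]=L\cap\Sigma^{n-1}$ for all
  $n\geq1$.
\end{prop}

\begin{proof}
  By Theorem~\ref{thm:eng}, $L$ is accepted by an automaton $A$ with a
  pushdown of order $j$ and some number $d$ of heads. On an input $x$,
  the heads move in $[0,|x|+1]$, the two extreme positions carrying
  the end markers. We may assume that they start at position $0$. We
  regard their positions as counters with bound $|x|+1$.

  Introduce a new letter $q_{r,a}$ for each $r\in[1,d]$ and
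  $a\in\Sigma$. With each transition of $A$ we associate a word as
  follows. For each head $r$, we first write $q_{r,a}$, $\zero_r$ or
  $\full_r$, according to whether the transition requires this head to
  scan the letter $a$, the left marker or the right marker. We then
  write $\inc_r$ or $\dec_r$ for each head $r$ which is moved right or
  left.

  Consider the sequences of transitions which are accepting as far as
  the control state and the pushdown are concerned, the input being
  ignored. Let $C_0$ be the set of concatenations of the associated
  words. It is accepted by a one-way automaton with a pushdown of
  order $j$, so it has order $j$ by Theorem~\ref{thm:dg}. The
  automaton $A$ accepts $x$ if and only if some word of $C_0$ can be
  executed with bound $|x|+1$, where $q_{r,a}$ is read as the test
  that counter $r$ holds a position $i\in[1,|x|]$ with $x_i=a$.

  These tests can be expressed by instructions. Let
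  \[
    \theta_{r,i}=\dec_r^{\,i}\ \zero_r\ \inc_r^{\,i},
    \qquad\qquad
    \beta_m=\inc_1^{\,m}\ \full_1\ \dec_1^{\,m}.
  \]
  The word $\theta_{r,i}$ applies exactly when counter $r$ equals $i$.
  The word $\beta_m$ applies to $(0,\ldots,0)$ exactly when the bound
  is $m$. Both restore the counters. Let $C$ be the set of words
  $x\,\beta_{|x|+1}\,u$ where $x\in\Sigma^*$ and $u$ is obtained from
  a word of $C_0$ by replacing each occurrence of a letter $q_{r,a}$,
  independently, by some $\theta_{r,i}$ with $x_i=a$. Then
  $C[n]=L\cap\Sigma^{n-1}$.

  It remains to give a grammar for $C$. Take a grammar of order at
  most $j$ for $C_0$, with axiom $Z_0$. Give all its non-terminals new
  parameters $\vec y=(y_{r,a})_{r,a}$ of type $o\to o$, which are
  passed on unchanged, and replace each letter $q_{r,a}$ by $y_{r,a}$.
  Let $f$, $g$ and $\vec z=(z_r)_{r\in[1,d]}$ be further variables of
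  type $o\to o$, and add the rules
  \begin{align*}
    \nt{Read}\,f\,\vec z\,\vec y&\to f\,(Z_0\,\vec y), &
    \nt{Or}\,f\,g\,t&\to f\,t,\\
    \nt{Read}\,f\,\vec z\,\vec y&\to
    a\,(\nt{Read}\,f'\,\vec z\,'\,\vec y\,')
    \quad\text{for }a\in\Sigma, &
    \nt{Or}\,f\,g\,t&\to g\,t.
  \end{align*}
  In the rule for the letter $a$, we put
  \[
    f'=\lambda t.\,\inc_1\,(f\,(\dec_1\,t)),\qquad
    z'_r=\lambda t.\,\dec_r\,(z_r\,(\inc_r\,t)),\qquad
    y'_{r,a}=\nt{Or}\,z'_r\,y_{r,a},
  \]
  and $y'_{r,a'}=y_{r,a'}$ for $a'\neq a$. The new axiom calls
  $\nt{Read}$ with $f=\lambda t.\,\inc_1(\full_1(\dec_1\,t))$, with
  $z_r=\zero_r$, and with a non-terminal without rules for each
  $y_{r,a}$.

  After $\nt{Read}$ has produced a word $x$, its argument $f$ writes
  $\beta_{|x|+1}$ and its argument $z_r$ writes $\theta_{r,|x|}$. Each
  use of $y_{r,a}$ writes an arbitrary word $\theta_{r,i}$ with
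  $x_i=a$. Hence the grammar generates $C$. The new parameters have
  order at most 1, so its order is at most $j$.
\end{proof}

Propositions~\ref{prop:simulation} and~\ref{prop:heads} together give
the following representation.

\begin{thm}
  \label{thm:padding}
  Let $k\geq6$, and let $L\subseteq\Sigma^*$ belong to
  $(k-5)$-$\EXP$. There is a language $M$ of order $k$ such that, for
  all $x\in\Sigma^*$,
  \[
    x\in L\iff x\,\pi_{|x|+1}\in M .
  \]
\end{thm}

\begin{proof}
  Apply both propositions with $j=k-4$, and take $n=|x|+1$.
\end{proof}

\subsection{Beyond context-sensitive languages}

\begin{thm}
  \label{thm:main}
  There is a language of order $6$ which is not context-sensitive.
\end{thm}

\begin{proof}
  By the time hierarchy theorem, some language $L$ in $1$-$\EXP$ is
  not decidable in time $O(2^{n^3})$. Let $M$ be the language of order
  6 given by Theorem~\ref{thm:padding}. If $M$ were context-sensitive,
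  it would be decidable in time $2^{O(m)}$ on words of length $m$. The
  word $x\,\pi_{|x|+1}$ has length $O(|x|^2)$, so $L$ would be
  decidable in time $2^{O(n^2)}$, a contradiction.
\end{proof}

Collapsible pushdown automata of order $k$ accept exactly the
languages of order $k$ \cite{HMOS08}. In terms of infinite automata,
the theorem thus reads as follows.

\begin{cor}
  There is a collapsible pushdown automaton of order $6$ whose
  transition graph is not trace-equivalent to any rational graph with
  rational sets of initial and final vertices.
\end{cor}

At higher orders the gap grows by one exponential per order. We stress
that the grammar is fixed in the next statement, and only the word is
given as input.

\begin{thm}
  \label{thm:elem}
  For every $k\geq6$, some language of order $k$ is
  $(k-5)$-$\EXP$-hard under logarithmic-space reductions. A language
  is elementary if and only if it reduces in logarithmic space to the
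  language of a grammar.
\end{thm}

\begin{proof}
  The map $x\mapsto x\,\pi_{|x|+1}$ is computable in logarithmic
  space. Applying Theorem~\ref{thm:padding} to a complete language for
  $(k-5)$-$\EXP$ gives the first statement. It follows that every
  elementary language reduces to the language of a grammar. The
  converse holds by Theorem~\ref{thm:ong}.
\end{proof}

\begin{rem}
  Theorem~\ref{thm:padding} gives a partial answer to the question of
  \cite{CM06} on tractable families. With $k=6$, it applies to every
  context-sensitive language $L$. The padded words $x\,\pi_{|x|+1}$
  with $x\in L$ are then exactly the padded words accepted by a graph
  which has bounded out-degree, a single initial vertex, and an
  unfolding with a decidable monadic second-order theory. This graph
  has $\eps$-edges, and it may also accept words which are not
  correctly padded. The latter cannot be avoided by any effective
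  construction, since emptiness is decidable for higher-order grammars
  and undecidable for context-sensitive ones.
\end{rem}

\subsection{One letter is enough}

The padding only serves to certify that no token has been lost. The
length of a word can do this as well.

\begin{thm}
  \label{thm:unary}
  There is a language of order $7$ over a one-letter alphabet which is
  not context-sensitive.
\end{thm}

\begin{proof}
  By the time hierarchy theorem, some language $X\subseteq\{0,1\}^*$
  is decidable in time $O(\exp_3(3\ell))$ on words of length $\ell$,
  but not in time $O(\exp_3(2\ell))$. Let $L$ be the set of words
  $a^m$ such that the binary expansion of $m$ belongs to $1X$. An
  integer $m$ with $\ell+1$ binary digits satisfies
  $2^\ell\leq m<2^{\ell+1}$. Hence $L$ belongs to $2$-$\EXP$, and it
  is not decidable in time $2^{O(2^m)}$. By
  Proposition~\ref{prop:heads}, there is a language $C$ of order 3
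  such that $C[n]\neq\emptyset$ if and only if $a^{n-1}\in L$.

  Apply the construction of Proposition~\ref{prop:simulation} to $C$,
  with the following changes. The first token is $\bul$ instead of
  $\#$. The rules of $\nt{Succ}$ and $\nt{Put}_a$, and the last rule
  of $\nt{Init}$, become
  \[
    \nt{Succ}\,v\,y\to v\,(v\,y),\qquad
    \nt{Put}_a\,k\,s\to k\,s,\qquad
    \nt{Init}\,\vec b\,p\,v\,s\to v\,(v\,(Z^*\,\vec b\,p\,s)).
  \]
  The resulting language $M\subseteq\{\bul\}^*$ has order 7. The token
  $v_i$ now writes $2^{i-1}$ letters. The description of paths in the
  proof of Proposition~\ref{prop:simulation} is unchanged, except for
  their labels. A path with bound $n$ which ends by printing the
  tokens $v_{i_1},\ldots,v_{i_n}$ has a label of length
  \[
    2^n+2^{i_1-1}+\cdots+2^{i_n-1}.
  \]

  Suppose that this length equals $2^{m+1}-1$. Its first term shows
  that $n\leq m$. A sum of $n+1$ powers of two has at most $n+1$
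  binary digits equal to 1, with equality only if the powers are
  distinct. Since $2^{m+1}-1$ has $m+1$ such digits, we get $n=m$, and
  all $n$ tokens are printed. Conversely, printing all $n$ tokens
  gives the length $2^{n+1}-1$. By Lemma~\ref{lem:complete}, for all
  $m\geq1$,
  \[
    \bul^{2^{m+1}-1}\in M\iff C[m]\neq\emptyset\iff a^{m-1}\in L .
  \]
  If $M$ were context-sensitive, $L$ would be decidable in time
  $2^{O(2^m)}$, a contradiction.
\end{proof}

\begin{rem}
  By \cite{IM08}, the languages of Theorems~\ref{thm:main}
  and~\ref{thm:unary} are not generated by safe grammars of any order.
  For trees and for deterministic automata, safety was shown to be a
  proper restriction by Parys \cite{Par12}.
\end{rem}

\section{Notions of embedding}
\label{sect:embedding}

In this last section we apply stores to the conjecture of Asada and
Kobayashi. We first recall its statement. We then show that iterating
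a single instruction contradicts it.

\subsection{Compatible quasi-orders}

Consider the simply typed $\lambda$-terms, without recursion, over a
finite ranked alphabet. A symbol of rank $m$ is a constant with $m$
arguments of type $o$ and a result of type $o$. The normal form of a
closed ground term is then a finite tree.

The \emph{homeomorphic embedding} $\sqsubseteq$ is the least relation
on trees such that, for every symbol $g$ of rank $m\geq0$:
\begin{itemize}
\item $g\,T_1\cdots T_m\sqsubseteq g\,T'_1\cdots T'_m$ if
  $T_i\sqsubseteq T'_i$ for all $i$;
\item $T\sqsubseteq g\,T'_1\cdots T'_m$ if $T\sqsubseteq T'_i$ for
  some $i$.
\end{itemize}
If $T\sqsubseteq T'$ and $T\neq T'$, then $T$ has fewer nodes than
$T'$. Kruskal's theorem \cite{Kru60} states that $\sqsubseteq$ is a
\emph{well-quasi-order}: every infinite sequence $T_1,T_2,\ldots$ has
indices $n<m$ with $T_n\sqsubseteq T_m$.

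\begin{defi}
  For each type $\tau$, let $\preceq_\tau$ be a quasi-order on the
  closed terms of type $\tau$ modulo $\beta\eta$-equivalence. This
  family is \emph{compatible} if $\preceq_o$ is the homeomorphic
  embedding of normal forms, and if $t\preceq_{\sigma\to\tau}t'$ and
  $u\preceq_\sigma u'$ imply $t\,u\preceq_\tau t'\,u'$.
\end{defi}

The conjecture of \cite{AK17} is that there is a compatible family in
which every $\preceq_\tau$ is a well-quasi-order.

\subsection{Church numerals are not well-quasi-ordered}

We use two symbols $\mathtt f$ and $+$ of rank 2, and two symbols
$\ee$ and $\bot$ of rank 0. The set $\Res(T)$ of \emph{resolutions} of
a tree is obtained by reading $+$ as a choice:
\begin{gather*}
  \Res(\ee)=\{\ee\},\qquad \Res(\bot)=\{\bot\},\qquad
  \Res(T_1+T_2)=\Res(T_1)\cup\Res(T_2),\\
  \Res(\mathtt f\,T_1\,T_2)=
  \{\mathtt f\,W_1\,W_2\mid W_1\in\Res(T_1),\ W_2\in\Res(T_2)\}.
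\end{gather*}
It is never empty. The resolutions of a closed ground term are those
of its normal form.

\begin{lem}
  \label{lem:res}
  If $T\sqsubseteq T'$, then every resolution of $T$ embeds in some
  resolution of $T'$.
\end{lem}

\begin{proof}
  We use induction on the definition of $\sqsubseteq$. In the first
  clause, if the common root is $+$ we choose the same side in both
  trees, and otherwise we treat each argument separately. In the
  second clause, the given resolution embeds in some resolution $W$ of
  $T'_i$. If the root of $T'$ is $+$, then $W$ is a resolution of
  $T'$. Otherwise we resolve the other argument arbitrarily, and
  obtain a resolution of $T'$ having $W$ as a subtree.
\end{proof}

Take $d=1$ and $\tD=o$ in Section~\ref{ssec:stores}, so that $\tK$ has
order 3. The Church numerals $N_m=\lambda g.\,\lambda k.\,g^m\,k$,
where $g$ is applied $m$ times, can be given the type
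$\nu=(\tK\to\tK)\to\tK\to\tK$, of order 5.

\begin{thm}
  \label{thm:kruskal}
  In every compatible family, $N_n\not\preceq_\nu N_m$ whenever
  $1\leq n<m$. In particular, $\preceq_\nu$ is not a well-quasi-order.
\end{thm}

\begin{proof}
  To the rules of Section~\ref{ssec:stores} we add
  \[
    \nt{Stop}\,s\to\ee,\qquad
    \nt{Print}\,k\,s\to
    s\,\big(\lambda v.\,\mathtt f\,v\,(k\,s)\big)\,
    \big(\lambda v.\,\mathtt f\,v\,(k\,s)\big),
  \]
  and we define $p_n$ as before. These rules involve no recursion. We
  can therefore read a non-terminal with right-hand sides
  $t_1,\ldots,t_r$ as the closed $\lambda$-term
  $\lambda\vec x.\,t_1+\cdots+t_r$, and a non-terminal without rules
  as $\lambda\vec x.\,\bot$. By induction on the definition of $\rhd$,
  if $t\rhd U$ then $\Res(t)$ and $\bigcup_{u\in U}\Res(u)$ are equal,
  except possibly for the tree $\bot$.

  Fix $n\geq1$. Choose distinct trees $v_1,\ldots,v_n$ over
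  $\{\mathtt f,\ee\}$, all of the same size. Let $s_0$ be the store
  $(0,v_1)\cdots(0,v_n)$, and let
  \[
    W=\mathtt f\,v_1\,(\mathtt f\,v_2\cdots(\mathtt f\,v_n\,\ee)\cdots).
  \]
  Let $s$ be a store whose tokens are among the $v_i$. By
  \eqref{eq:draw}, the resolutions of $p_n\,s$ include all combs
  $\mathtt f\,v_{i_1}(\cdots(\mathtt f\,v_{i_n}\,\ee)\cdots)$ whose
  tokens occur in $s$. Any other resolution is a comb with fewer than
  $n$ tokens, ending in $\bot$. Hence no resolution of $p_n\,s$ is
  larger than $W$, and $W$ is one of them if and only if all of
  $v_1,\ldots,v_n$ occur in $s$.

  For $m\geq1$, let $T_m$ be the normal form of
  \[
    N_m\ (\nt{Do}\ b^n_{\inc_1})\ p_n\ s_0 .
  \]
  By Lemma~\ref{lem:do}, the resolutions of $T_m$ are, up to $\bot$,
  those of the terms $p_n\,s$ where $s$ is reached from $s_0$ by $m$
  steps of $\step{\inc_1}$. None of them is larger than $W$. By
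  Lemma~\ref{lem:complete}, $W$ is one of them if and only if
  $\inc_1^{\,m}$ is $n$-executable, that is, if and only if $m\leq n$.

  Suppose now that $N_n\preceq_\nu N_m$ with $m>n$. The three
  arguments above do not depend on $m$, so reflexivity and
  compatibility give $T_n\sqsubseteq T_m$. Since $W\in\Res(T_n)$,
  Lemma~\ref{lem:res} shows that $W$ embeds in a resolution of $T_m$.
  This resolution is not larger than $W$, so it equals $W$. This
  contradicts $m>n$.
\end{proof}

\section{Conclusion}

Without safety, the hierarchy of higher-order languages does not fit
into the context-sensitive level of Chomsky's hierarchy, and the
corresponding infinite automata are not all trace-equivalent to
rational graphs. The reason is that a grammar can record finitely many
choices in a collection and later choose from that collection again.
Limiting the size of the collection to the number of items which must
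appear in the output turns this ability into exact counting.

Several questions are left open by this work. We do not know whether 6
is the least order at which context-sensitivity fails. Our
construction needs the terms $b_\iota^n$, of order 5, to be passed as
parameters, so going lower would seem to require another idea. The
exact complexity of the languages of order $k$, between the bounds of
Theorems~\ref{thm:elem} and~\ref{thm:ong}, also remains to be
determined. Theorem~\ref{thm:kruskal} says nothing about types of
order 4, and it refutes only the hypothesis of the pumping lemma of
\cite{AK17}, not its conclusion.

Finally, our grammars make a very large number of silent
non-deterministic choices. The construction therefore does not apply
to deterministic collapsible pushdown automata. Nor does it decide the
two conjectures of \cite{CM06} on synchronized graphs of finite degree
and on sequential synchronous graphs.

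\end{document}
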